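\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tO}{\tilde O}
\newcommand{\tOm}{\tilde\Omega}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Id}{\mathit{Id}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}

\title{No Distributed MST Algorithm in the $KT_1$ Model\\
has Near-Optimal Time and Message Complexities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the {\em minimum spanning tree} (MST) problem in the CONGEST model, when every
vertex initially knows the identities of its neighbors (the $KT_1$ model). On an $n$-vertex
graph of hop-diameter $D$, the problem can be solved in $\tO(D+\sqrt n)$ rounds, and King et
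al.~\cite{KKT15} solved it with $\tO(n)$ messages. Each bound is near-optimal. Gmyr and
Pandurangan~\cite{GP18} asked if a single algorithm can attain both.

We show that the answer is negative. Every algorithm with running time $\tO(D+\sqrt n)$ must
send $\tOm(n^{31/30})$ messages. More generally, for every constant $0<\delta<1$, running
time $\tO(D+n^{1-\delta})$ requires $\tOm(n^{1+\delta/15})$ messages. These bounds hold for
{\em arbitrary} randomized Monte Carlo algorithms, which need not be comparison-based. They
also apply to approximate MST and to broadcast.
\end{abstract}

\section{Introduction}

\subsection{Background and New Results}

The study of distributed MST algorithms has always had two goals: few rounds and few
messages. On a graph with $n$ vertices, $m$ edges and hop-diameter $D$, the algorithm of
Gallager et al.~\cite{GHS83} sends $O(m+n\log n)$ messages, and that of Kutten and
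Peleg~\cite{KP98} runs for $O(D+\sqrt n\log^* n)$ rounds. The latter bound is tight up to
polylogarithmic factors~\cite{PR00}. In the {\em clean network} ($KT_0$) model, where a
vertex starts out knowing only its own identity, $\Omega(m)$ messages are
necessary~\cite{AGPV90,KPPRT15}. In that model the two goals are compatible. Pandurangan et
al.~\cite{PRS17} achieved time $\tO(D+\sqrt n)$ together with $\tO(m)$
messages,\footnote{We write $\tO$ and $\tOm$ when polylogarithmic factors in $n$ are
suppressed.} and Elkin~\cite{Elk17} did so deterministically.

As noted in \cite{Elk17}, the $\Omega(m)$ bound does not extend to general algorithms in the
$KT_1$ model, where a vertex also knows the identities of its neighbors. There, King et
al.~\cite{KKT15} compute an MST with only $\tO(n)$ messages, in time $\tO(n)$. Ghaffari and
Kuhn~\cite{GK18} and Gmyr and Pandurangan~\cite{GP18} achieved time $\tO(D+\sqrt n)$ with
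$\tO(n^{3/2})$ messages. More generally, time $\tO(D+n^{1-\delta})$ is possible with
$\tO(n^{1+\delta})$ messages, for $0\le\delta\le 1/2$. Gmyr and Pandurangan write:
\begin{quote}
{\em ``\ldots it is an open question whether one can design a randomized (non-comparison
based) MST algorithm that takes $\tO(D+\sqrt n)$ time and $\tO(n)$ messages in the $KT_1$
model.''}
\end{quote}
The question was raised again in \cite{DPRS24}. Recently Izumi et al.~\cite{IKM26} obtained
time $\tO(n^{1/6}D+\sqrt n)$ with $\tO(n^{4/3})$ messages, and they too list it as open.

We prove that no such algorithm exists. If an algorithm computes an MST within
$\lambda\cdot D$ rounds on all $n$-vertex graphs of diameter at most $D$, where
$D\ge128\lambda$, then it sends at least
\[
 \frac{n\cdot (n/D)^{1/15}}{\lambda^{O(1)}\cdot\log n}-n
\]
messages (Theorem~\ref{thm:main}). The algorithm may use shared randomness, may err with
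probability $1/3$, and may perform any computation on identities. All vertices wake up
together and know $n$ and $D$.

Taking $D=\sqrt n$ shows that time $\tO(D+\sqrt n)$ requires $\tOm(n^{31/30})$ messages. The
conflict between the two measures is polynomial: for some constant $\gamma>0$, no algorithm
has time $(D+\sqrt n)\cdot n^{\gamma}$ and message complexity $n^{1+\gamma}$.

The result also covers much slower algorithms. Time $\tO(D+n^{1-\delta})$ requires
$\tOm(n^{1+\delta/15})$ messages. So the trade-off of \cite{GP18} has the right form, up to
the constant that multiplies $\delta$. In addition, if an algorithm sends $n^{1+o(1)}$
messages and has time $\tO(D+n^{x})$, then $x\ge1$. In this sense the linear running time of
\cite{KKT15} is the best possible.

We have not optimized the constant $1/15$, and the exact exponent for time-optimal
algorithms, which lies between $31/30$ and $3/2$, remains open. Our hard instances for these
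algorithms have diameter about $\sqrt n$, so better algorithms for networks of much smaller
diameter are not ruled out.

\subsection{Technical Overview}

The hard network is a ring of about $D$ {\em segments}. A segment has $N\approx n/D$
vertices, arranged in $t\approx\lambda$ layers, and a single {\em shortcut} edge joins its
first layer to its last one. A fast algorithm has to use many of the shortcuts. It has ample
time to search each segment, so an argument based on locality is of no help. We therefore
give each segment a coordinator, allow any number of rounds, and prove that $N^{1+\Omega(1)}$
bits are needed just to notice the shortcut.

The difficulty is that every edge is known to two vertices. One would like to argue that each
endpoint of the shortcut, separately, goes unnoticed. This is false. In the linear sketches
of \cite{AGM12,KKT15} the two endpoints of an edge make opposite contributions, so an
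identity that is added to just one list of neighbors is detected with $\tO(N)$ bits. Each
endpoint leaves a trace. We have to show that the two traces cancel, and to do so for a
protocol that has no algebraic structure.

In our segment, a layer consists of a large {\em base} and many small {\em clusters}. A
cluster contains {\em terminals} and {\em connectors}, and only the connectors are adjacent
to the base. The first step shows that a terminal can gain a neighbor without a change in any
message of its cluster, provided that some edges of the cluster are redrawn. The resulting
change in the edges between the connectors and the base is the trace.

Terminals of consecutive layers are joined by many random edges, called {\em links}. There
are so many of them that the protocol cannot keep track of a typical one. We deduce that the
two traces of a link cancel.

Now the trace of a terminal depends on its identity and on the identity of its new neighbor,
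but not on the layer of that neighbor. Take one cluster in each layer, and imagine that their
terminals carry just two identities, which alternate along the layers. Insert links between
the layers $(1,2),(3,4),\ldots,(t-1,t)$, and then delete links between the layers
$(2,3),(4,5),\ldots,(t-2,t-1)$. None of these operations is noticed. What remains is a trace
in layer $1$ and a trace in layer $t$, which are exactly the traces of the shortcut.

No legal network repeats identities in this way, so the experiment needs a justification. We
condition on the inputs and histories of a small sample of other vertices. This makes the $t$
clusters nearly independent, and lets us draw each of them separately. The connectors keep
the identities of the terminals out of the sample.

\subsection{Related Work}

Awerbuch et al.~\cite{AGPV90} proved $\Omega(m)$ lower bounds in $KT_1$ for comparison-based
algorithms, and for deterministic algorithms with a very large range of identities.
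Robinson~\cite{Rob21} proved a lower bound for general $KT_1$ algorithms that construct sparse
spanners. It is superlinear only for sublogarithmic stretch. Robinson and Tan~\cite{RT26}
gave polynomial lower bounds for one-round connectivity sketches with very small error.

With messages of unbounded size, $\tO(D)$ rounds and $\tO(n)$ messages suffice for
MST~\cite{DPRS24}. With short messages, time $\tO(D+\sqrt n)$ can be achieved by a gossip
algorithm, in which a vertex calls one neighbor per round~\cite{DMP26}.

The idea of hiding a shortcut in a long dense graph comes from the candidate hard instance of
Filtser et al.~\cite{FKN21} for spanner sketches. Lower bounds of this kind for restricted
classes of linear sketches were proved in \cite{CKL22,AKY22}. Our conditioning step is a form
of the pinning, or correlation rounding, technique of Montanari~\cite{Mon08} and of
Raghavendra and Tan~\cite{RT12}. We also use direct-sum arguments in the style of
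\cite{BJKS04}, and averaging over symmetric players as in \cite{PVZ12}.

\section{Preliminaries}
\label{sec:prel}

\paragraph{Networks.}
In the synchronous CONGEST$(b\log n)$ model, an edge carries one message of $O(b\log n)$ bits
per round in each direction. The standard model has $b=1$. Identities are distinct numbers in
$[n^2]$, and weights are polynomial in $n$. A vertex initially knows its identity, the
identities of its neighbors and the weights of its edges. It must output which of its edges
belong to the tree. All vertices can read a common random string, which subsumes private
coins.

\paragraph{Coordinator protocols.}
Consider a graph on $N$ vertices, in which each vertex $w$ has a layer number and an identity
$\Id(w)$. Here identities may repeat. The {\em input} of $w$ consists of its layer number, its
identity, and the multiset of the identities of its neighbors.

A coordinator, who has no input, addresses the vertices through a uniformly random numbering
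$\rho$. In each step it picks a number and a bit, as a function of the history so far, and
sends the bit to the vertex with this number. The vertex replies with one bit, which is a
fixed function of its input and of the bits it has received. A protocol has {\em cost}
$k\ge1$ if it always stops within $kN$ steps.

We denote the full history by $\Pi$. The {\em local history} $\pi_w$ lists the bits that $w$
received and sent, and $|\pi_w|$ is the number of its steps. A prefix-free encoding gives
$H(\pi_w)=O(1+\E|\pi_w|)$. An input is {\em consistent} with a local history if it produces
the recorded replies from the recorded incoming bits. We will often use the
{\em rectangle property}: given $\rho$, a feasible history $\Pi$ occurs if and only if the
input of every vertex is consistent with its local history.

\paragraph{Information theory.}
Entropy $H$, mutual information $I$ and Kullback--Leibler divergence are measured in nats.
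Total variation distance is denoted by $\TV$. We need three standard facts.
\begin{enumerate}
\item[(F1)] Divergence $x$ implies total variation distance at most $\sqrt{x/2}$ (Pinsker's
inequality).
\item[(F2)] The divergence from a product distribution is at least the sum of the divergences
of the marginals. In particular, if $X_1,X_2,\ldots$ are independent given $\Gamma$, then
$\sum_i I(X_i;S\mid\Gamma)\le H(S)$.
\item[(F3)] If $\E\, e^{Z_s}\le1$ for every fixed $s$, then $\E\, Z_S\le H(S)$ for every
random variable $S$ with finitely many values. Indeed, with $p(s)=\Pr[S=s]$, Jensen's
inequality gives $\E[Z_S+\ln p(S)]\le\ln\E\sum_s p(s)e^{Z_s}\le0$.
\end{enumerate}

\section{The Lower Bound and its Analysis}
\label{sec:lb}

\paragraph{Segments.}
Let $t\ge4$ be even, let $\kappa\ge2$ be an integer, and set $r=\kappa^3$ and
$K=\kappa^{12}$. A segment has $t$ layers. Layer $a$ consists of a {\em base} $B_a$ of $Kr$
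vertices, and of $2K$ {\em clusters} $C_{1,a},\ldots,C_{2K,a}$. A cluster has $r$
{\em connectors} and $r$ {\em terminals}. The first terminal of $C_{i,a}$ is denoted by
$u_{i,a}$. The number of vertices is
\[ N=5tKr=5t\kappa^{15}. \]
The clusters $C_{i,1},\ldots,C_{i,t}$ form {\em row} $i$. Rows $1,\ldots,K$ are
{\em regular}, and the other rows are {\em spare}. The distribution $P$ is given by the
following independent choices.
\begin{itemize}
\item Every vertex gets a uniform identity from $[N^2]$.
\item A terminal and a connector of the same cluster are adjacent with probability $1/2$.
\item A connector and a base vertex of the same layer are adjacent with probability $1/2$.
\item Every regular row $i$ gets a uniform {\em state} $\tau_i\in\{0,\ldots,t-1\}$. If
$\tau_i=a>0$, the row contains the edge $\{u_{i,a},u_{i,a+1}\}$, called its {\em link}.
\end{itemize}
Let $P_a$ be $P$ conditioned on $\tau_1=a$. Let $Q$ be obtained from $P_0$ by adding the
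{\em shortcut} $\{u_{1,1},u_{1,t}\}$. In Section~\ref{sec:hide} we prove that for some
absolute constant $c_0$, every protocol of cost $k$ satisfies
\begin{equation}
\label{eq:hide}
 \TV(\Pi\text{ under }P_0,\ \Pi\text{ under }Q)\le t^{c_0}\sqrt{k/\kappa}.
\end{equation}
Here we derive the lower bound from this inequality.

\paragraph{The network.}
Fix integers $\lambda\ge2$ and $128\lambda\le D\le n$, and an integer $\alpha\ge1$ that is at
most polynomial in $n$. Consider an algorithm which, on every $n$-vertex graph of diameter at
most $D$, {\em succeeds} with probability at least $2/3$. This means that it outputs an
$\alpha$-approximate MST within $T=\lambda D$ rounds, and sends at most $M$ messages. We cut
off all executions after $T$ rounds.

Set $t=32\lambda$ and $\ell=2\lfloor D/8\rfloor$. Then $\ell,t\le D/4$ and $T\le\ell t/4$.
Let $\kappa$ be the largest integer with $\ell(N+t)\le n$. If there is no such $\kappa\ge2$,
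then $n/D=O(\lambda)$ and the bound that we are proving is trivial. Otherwise
\begin{equation}
\label{eq:kappa}
 \ell N=\Omega(n)\qquad\text{and}\qquad\kappa=\Omega\big((n/(Dt))^{1/15}\big).
\end{equation}

Take a cycle of {\em hubs} $z_0,\ldots,z_{\ell t-1}$. For $g=0,\ldots,\ell-1$, draw an
independent segment from $Q$, conditioned on its identities being distinct. (This event has
probability at least $1/2$.) Add $gN^2$ to its identities, and join every vertex of its layer
$a$ to the hub $z_{gt+a-1}$. Attach leaves to $z_0$ until there are $n$ vertices. Hubs and
leaves get fixed unused identities from $[n^2]$.

Every vertex is within distance $t$ of the first hub of some segment. Thanks to the shortcuts,
the first hubs of consecutive segments are at distance at most $4$. So the diameter is at most
$2t+2\ell\le D$.

Let $e=\{z_0,z_1\}$, $e'=\{z_{\ell t/2},z_{\ell t/2+1}\}$ and $\omega=2\alpha n$. The edges
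inside the segments have weight $\omega^2$, the edge $e'$ has weight $\omega$, and all other
edges except $e$ have weight $1$. We compare two executions on the same graph and with the
same random string. In the first, $e$ has weight $1$. The optimum is $n-1$, so a successful
execution omits $e'$. In the second, $e$ has weight $\omega^2$. The optimum is below
$2\omega$, and every spanning tree without $e'$ weighs at least $\omega^2$, so a successful
execution selects $e'$.

Call a segment {\em light} in an execution if at most $M'=40M/\ell$ messages are sent from or
to its vertices. (Hubs do not belong to segments.)

\begin{lemma}
\label{lm:sim}
For some $k=O(b(1+M/n)\log n)$ the following holds. For each of the two executions and each
segment, the probability that the segment is light and its shortcut carries a message is at
most $2t^{c_0}\sqrt{k/\kappa}$.
\end{lemma}

\begin{proof}
Fix the random string and the other segments. We describe a protocol on the given segment. The
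coordinator collects all layer numbers and identities, and stops if two identities coincide.
It then simulates the execution, playing all vertices outside the segment by itself. A vertex
of the segment can run the algorithm, since its input determines its initial knowledge in the
network.

For each vertex of the segment the coordinator stores an {\em alarm}: the next round up to $T$
in which the vertex would send a message if it received nothing more. In that round the
coordinator collects its messages one by one, with their addressees. It delivers every message
addressed to the segment, together with the sender and the round number. After collecting from
a vertex or delivering to it, it asks for the new alarm. It stops as soon as more than $M'$
messages have been handled. Since $T\le n$, this takes $O((N+bM')\log n)$ steps. By
\eqref{eq:kappa}, the cost $k$ is as stated.

Consider the event that $\Pi$ records a message between layers $1$ and $t$ of the segment. It
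is impossible under $P_0$, so by \eqref{eq:hide} its probability under $Q$ is at most
$t^{c_0}\sqrt{k/\kappa}$. Conditioning on distinct identities at most doubles it.
\end{proof}

Suppose that $2t^{c_0}\sqrt{k/\kappa}\le1/200$. Count the pairs (execution, segment) in which
the segment is light and its shortcut is used. The expected count is at most $\ell/100$, so
it exceeds $\ell/20$ with probability at most $1/5$. Both executions succeed with probability
at least $1/3$. Hence there is an outcome in which both succeed and the count is at most
$\ell/20$.

A successful execution has at most $\ell/40$ segments that are not light. So in this outcome
at most $\ell/10$ shortcuts are used in the two executions together. Delete all other
shortcuts, and call the resulting graph $G'$.

Place each vertex at the position of its hub on the cycle. A shortcut changes the position by
$t-1$, and any other edge changes it by at most $1$. So the distance in $G'$ from
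$\{z_0,z_1\}$ to $z_{\ell t/2}$ is at least $\ell t/2-1-\ell t/10>\ell t/4\ge T$. All messages
travel on edges of $G'$. By induction on $i$, a vertex at distance more than $i$ from
$\{z_0,z_1\}$ in $G'$ has the same state after $i$ rounds of either execution. Thus
$z_{\ell t/2}$ makes the same decision about $e'$ in both executions, a contradiction.

It follows that $k\ge\kappa/t^{O(1)}$. The same argument applies when $z_0$ has to broadcast
one bit, with one execution for each value of the bit. Together with \eqref{eq:kappa}, this
proves our main result.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c$ with the following property. Let $\lambda\ge2$ and
$128\lambda\le D\le n$ be integers. Suppose that a randomized algorithm in the $KT_1$
CONGEST$(b\log n)$ model, on every $n$-vertex graph of diameter at most $D$, with probability
at least $2/3$ computes an MST within $\lambda D$ rounds and $M$ messages. Then
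\[ M+n\ \ge\ \frac{n\cdot(n/D)^{1/15}}{b\cdot\lambda^{c}\cdot\log n}. \]
The same holds for $\mathrm{poly}(n)$-approximate MST, and for broadcasting one bit.
\end{theorem}

Applying the theorem with diameter bound $\lceil n^{1-\delta}\rceil$, and with $\lambda$
either polylogarithmic or a small power of $n$, gives the following.

\begin{corollary}
Fix $0<\delta<1$. In the $KT_1$ CONGEST model, every MST algorithm with running time
$\tO(D+n^{1-\delta})$ sends $\tOm(n^{1+\delta/15})$ messages. In particular, time
$\tO(D+\sqrt n)$ requires $\tOm(n^{31/30})$ messages. Moreover, for some
$\gamma=\gamma(\delta)>0$, no MST algorithm has both running time
$O((D+n^{1-\delta})n^\gamma)$ and message complexity $O(n^{1+\gamma})$.
\end{corollary}

\section{Hiding a Shortcut}
\label{sec:hide}

In this section we prove \eqref{eq:hide}. Fix a protocol of cost $k\le\kappa$, and let
$\epsilon=\sqrt{k/\kappa}$. A quantity is {\em small} if it is at most $t^{O(1)}\epsilon$. Two
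distributions are {\em close}, written $\approx$, if their total variation distance is small.
These notions are preserved by $t^{O(1)}$ uses of the triangle inequality, and by conditioning
on the value of $\tau_1$. By (F1) and concavity, an expected divergence of
$t^{O(1)}\epsilon^2$ implies closeness.

The symbols $\E$, $H$, $I$ refer to $P$, and $\E_0$, $H_0$, $I_0$ refer to $P_0$. The letters
$a,b,c$ now denote layers. We abbreviate $C_a=C_{1,a}$, $u_a=u_{1,a}$ and $\tau=\tau_1$.

\paragraph{Symmetries.}
Suppose that a permutation of the vertices preserves the layers and the distribution of the
edges. Since $\rho$ is uniform, it also preserves the joint distribution of the edges, the
identities, $\rho$ and the local histories. Under both $P$ and $P_0$ we may permute the
vertices of a base, or the spare clusters of a layer. Under $P$ we may permute the regular
rows. Under $P_0$ row $1$ has no link, so we may exchange $C_a$ with a spare cluster of layer
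$a$, and we may permute the terminals or the connectors of $C_a$.

Averaging the $kN=5tkKr$ steps over these symmetries gives
\begin{equation}
\label{eq:budget}
\begin{aligned}
 \E|\pi_w|&\le5tk &&\text{for every base vertex } w,\\
 \E\textstyle\sum_{w\in\text{row } i}|\pi_w|&\le5tkr &&\text{for every row } i,\\
 \E_0|\pi_w|&\le5tk &&\text{for every } w \text{ in a base or in row }1.
\end{aligned}
\end{equation}
The corresponding entropies obey the same bounds, up to a constant factor.

\subsection{A Cluster Absorbs an Extra Neighbor}

Let $w$ be a vertex, $S$ a set of other vertices, and $p\notin S\cup\{w\}$. Let $n_1$ be the
number of ways to choose the edges between $w$ and $S$ so that the input of $w$ is consistent
with $\pi_w$, when $p$ is made a neighbor of $w$ and all remaining edges are left as they are.
Define $n_0$ in the same way, with $p$ made a non-neighbor. The actual input is consistent, so
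$n_0+n_1>0$. The {\em bias} is
\[ \beta(w,S,p)=\frac{n_1-n_0}{n_1+n_0}. \]
Let $S_a$ be the set of the first $\kappa$ connectors of $C_a$.

\begin{lemma}
\label{lm:bias}
We have $\E_0\,\beta(w,S,p)^2=O(tk/|S|)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $w$ is a connector of $C_a$, $S\subseteq B_a$ has $r$ vertices, and $p=u_a$;
\item[(ii)] $w=u_a$, $S=S_a$, and $p=u_b$ for some $b\ne a$.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\em reference} vertex is a vertex of $B_a\setminus S$ in case (i), and a connector of $C_a$
outside $S$ in case (ii). We first prove the bound with a reference vertex $q$ in place of $p$.

Let $S^+=S\cup\{q\}$. Let $J\ni w$ be a set of $|S|$ connectors of $C_a$ in case (i), and of
$|S|$ terminals of $C_a$ in case (ii). For $v\in J$, let $\mu_v$ be the fraction of the choices
of edges between $v$ and $S^+$ that are consistent with $\pi_v$.

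Condition on $\rho$, the identities, and all edges except those between $J$ and $S^+$. The
conditional probability of $\Pi$ is at most $\prod_{v\in J}\mu_v$. Also, $\Pi$ is now determined
by the local histories of $J\cup S^+$, whose total entropy is $O(tk|S|)$. Hence
$\sum_{v\in J}\E_0\ln(1/\mu_v)=O(tk|S|)$, and by symmetry $\E_0\ln(1/\mu_w)=O(tk)$.

The uniform distribution on the consistent choices for $w$ has divergence $\ln(1/\mu_w)$ from
the uniform distribution on all choices. Its marginal at $q'\in S^+$ has probabilities
$(1\pm\beta(w,S^+\setminus\{q'\},q'))/2$. By (F1) and (F2),
\[ \sum_{q'\in S^+}\beta(w,S^+\setminus\{q'\},q')^2\le2\ln(1/\mu_w). \]
The terms have equal expectations, so
\begin{equation}
\label{eq:ref}
 \E_0\,\beta(w,S,q)^2=O(tk/|S|).
\end{equation}

Next we use the fact that the input of $w$ does not tell $p$ from a reference vertex. We form
$s$ disjoint pairs $(p_i,q_i)$. In case (i), $s=r$, the $p_i$ are the terminals of $C_a$, and
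the $q_i$ are fixed reference vertices. In case (ii), the $q_i$ are all the reference vertices
that are not adjacent to $w$, and the $p_i$ are the first $s$ terminals of $C_b$.

The {\em item} of a vertex is its identity together with the bit that says if it is adjacent
to $w$. Condition on which vertices are paired, on the input of $w$, on the items of $S$, and
on the unordered pair of items of $p_i$ and $q_i$ for each $i$. In both cases, the orders
within the pairs are then uniform and independent.

For a fixed local history $\pi$, let $g_\pi(v)\in[0,1]$ be $\beta(w,S,v)^2$ computed with $\pi$
in place of $\pi_w$, or $0$ if this is undefined. Under our conditioning, $g_\pi(v)$ depends
only on the item of $v$. For $x,y\in[0,1]$ we have $(e^{x/4-y}+e^{y/4-x})/2\le1$, because the
left side is convex and the inequality holds at the four corners. Therefore
\[ \E_0\exp\Big(\sum_{i\le s}\big(g_\pi(p_i)/4-g_\pi(q_i)\big)\Big)\le1 . \]
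The $q_i$ come from a fixed set of at most $r$ reference vertices. So (F3) and \eqref{eq:ref}
give
\[ \E_0\sum_{i\le s}\beta(w,S,p_i)^2\le 4H_0(\pi_w)+O(rtk/|S|)=O(rtk/|S|). \]
By the symmetry among the terminals in the cluster of $p$, the left side equals
$\E_0[s\cdot\beta(w,S,p)^2]$. This settles case (i). In case (ii), $s$ is binomial with
parameters $r-\kappa\ge3r/4$ and $1/2$. By Chebyshev's inequality, $s\ge r/4$ except with
probability $O(1/r)$, and the bound follows.
\end{proof}

A {\em block} is a set $W=W_1\cup\cdots\cup W_t$, where $W_a\subseteq B_a$ and $|W_a|=r$. Fix a
block; it will be specified in Lemma~\ref{lm:pin}. The {\em ports} of a cluster $C_{i,a}$ are
the $r^2$ pairs formed by its connectors and $W_a$. Its {\em free pairs} are its ports, and the
$\kappa$ pairs formed by $u_{i,a}$ and its first $\kappa$ connectors. Let $Y_a$ be the $0/1$
matrix that says which ports of $C_a$ are edges, and let $Y=(Y_1,\ldots,Y_t)$.

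Let $\cH_a$ be the set of settings of the free pairs of $C_a$ that make every vertex of $C_a$
consistent with its local history, when $u_a$ has no neighbor outside $C_a$. For an identity
$x$, define $\cH_a(x)$ in the same way, when $u_a$ has one neighbor outside $C_a$ and its
identity is $x$. All remaining edges are left as they are. For $a\ne b$, put
\[
 \cH^0=\prod_c\cH_c,\qquad
 \cH^{a,b}=\cH_a(\Id(u_b))\times\cH_b(\Id(u_a))\times\prod_{c\ne a,b}\cH_c,\qquad
 \theta^{a,b}=\frac{|\cH^{a,b}|}{|\cH^0|}.
\]
Thus $\cH^0$ and $\cH^{a,b}$ consist of the settings that agree with the local histories of row
$1$, when this row has no edge between terminals, or just the edge $\{u_a,u_b\}$, respectively.

\begin{lemma}
\label{lm:absorb}
For all $a\ne b$, the quantity $\E_0\max\{0,1-\theta^{a,b}\}$ is small.
\end{lemma}

\begin{proof}
Let $\beta_w=\beta(w,W_a,u_a)$ for $w\in S_a$, let $\beta=\beta(u_a,S_a,u_b)$, and let
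$\eta=|\beta|+\sum_{w\in S_a}|\beta_w|$. By Lemma~\ref{lm:bias},
$\E_0\,\eta=O(\sqrt{tk/\kappa}+\kappa\sqrt{tk/r})$, which is small.

Once the edges between $u_a$ and $S_a$ are chosen, the connectors choose their ports
separately. The number of consistent ways to do so is proportional to
$\prod_{w\in S_a}(1\pm\beta_w)$, with the plus sign for the neighbors of $u_a$. We obtain
$|\cH_a(\Id(u_b))|$ and $|\cH_a|$ by summing this number over the choices that are consistent
with $\pi_{u_a}$, with and without the extra neighbor. The numbers of terms in the two sums have
ratio $(1+\beta)/(1-\beta)$. Hence $|\cH_a(\Id(u_b))|/|\cH_a|\ge1-O(\eta)$ whenever
$\eta\le1/2$, and this bound is trivial for larger $\eta$. The same reasoning applies to $C_b$,
and $\theta^{a,b}$ is the product of the two ratios.
\end{proof}

Under $P_0$, define {\em $(a,b)$-resampling} as follows. Redraw the free pairs of $C_a$
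uniformly from $\cH_a(\Id(u_b))$, and independently those of $C_b$ from $\cH_b(\Id(u_a))$. If
one of these sets is empty, the corresponding cluster is left unchanged. Let $Y^{a,b}$ be the
resulting value of $Y$. When $\theta^{a,b}>0$, resampling maps the uniform distribution on
$\cH^0$ to the uniform distribution on $\cH^{a,b}$.

\subsection{Pinning}

Let $\Lambda$ be the identities of all base vertices and all connectors. Let $X_i$ consist of
the identities of the terminals of row $i$, and of the set of edges that touch this row. The
variables $\Lambda,X_1,\ldots,X_{2K}$ are independent. Let $\bar\pi$ be the local histories of
row $1$, and let $\Delta=(X_1,\bar\pi)$. Under $P_0$, the variable $\Delta$ splits into the
parts $\Delta^a=(X^a,\bar\pi^a)$ that belong to the clusters $C_a$.

Let $L=\kappa^4$. Fix disjoint blocks $W^1,\ldots,W^L$, and disjoint sets $R^1,\ldots,R^L$, each
of $L$ regular rows other than row $1$. The {\em sample} $F_j$ consists of
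\begin{itemize}
\item the set of edges that touch $W^j$, and $X_i$ for all $i\in R^j\cup\{K+j\}$;
\item the local histories of all vertices of $W^j$ and of these $L+1$ rows.
\end{itemize}
Write $\Xi_j=(\Lambda,F_1,\ldots,F_{j-1})$.

\begin{lemma}
\label{lm:pin}
There is an index $j$ for which the following hold, with $\Xi=\Xi_j$ and $W=W^j$.
\begin{enumerate}
\item[(i)] Under each of $P_0,\ldots,P_{t-1}$, the tuple $(\Id(u_1),\ldots,\Id(u_t),Y)$ is close
to being uniform and independent of $\Xi$.
\item[(ii)] $I(\Delta;F_j\mid\Xi,Y)\le t^{O(1)}\epsilon^2$.
\item[(iii)] Under $P_0$, the distribution of $(\Xi,\Delta^1,\ldots,\Delta^t)$ is close to the
one obtained by drawing $\Xi$, and then drawing each $\Delta^a$ independently from its
distribution given $\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the chain rule and \eqref{eq:budget}, the sum over $j\le L$ of the left side below is
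$O(tkr)$. Since $r/L=1/\kappa$, there is a $j$ with
\begin{equation}
\label{eq:j}
 I(\bar\pi;F_j\mid X_1,\Xi_j)+\sum_a I_0(\bar\pi^a;F_j\mid X^a,\Xi_j)=O(t\epsilon^2).
\end{equation}
Fix this $j$. Let $Y^-$ be the set of edges between row $1$ and the blocks
$W^1,\ldots,W^{j-1}$.

Let $\Gamma$ be $(\Xi,F_j)$ with the local histories removed. By \eqref{eq:budget}, the removed
histories have entropy $O(t^2kL^2r)=O(t^2k\kappa^{11})$. At least $K/2$ regular rows, including
row $1$, lie outside $R^1,\ldots,R^L$. Their variables $X_i$ are independent given $\Gamma$.
Exchanging two of these rows only permutes the entries of $\Gamma$. So (F2) gives
$I(X_1;\Xi,F_j\mid\Gamma)=O(t^2\epsilon^2)$. Also, $\Gamma$ determines $(Y^-,Y)$, and reveals
nothing else about $X_1$. This proves the first of the following bounds. The second follows by
the same argument with $F_j$ omitted.
\begin{equation}
\label{eq:ds}
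 I(X_1;\Xi,F_j\mid Y^-,Y)=O(t^2\epsilon^2),\qquad I(X_1;\Xi\mid Y^-)=O(t^2\epsilon^2).
\end{equation}

The tuple $(\tau,\Id(u_1),\ldots,\Id(u_t),Y)$ is a function of $X_1$, and it is uniform and
independent of $Y^-$. By \eqref{eq:ds}, its mutual information with $\Xi$ is
$O(t^2\epsilon^2)$. Applying (F1) and conditioning on $\tau$ gives (i).

The quantity in (ii) equals $I(X_1;F_j\mid\Xi,Y)+I(\bar\pi;F_j\mid X_1,\Xi)$. The two terms are
bounded by \eqref{eq:ds} and \eqref{eq:j}.

The divergence between the two distributions in (iii) is
$\sum_aH_0(\Delta^a\mid\Xi)-H_0(\Delta\mid\Xi)$. By the chain rule, it is at most
\[
 \Big(\sum_aH_0(X^a\mid\Xi)-H_0(X_1\mid\Xi)\Big)
 +\sum_aI_0\big(\bar\pi^a;(\Delta^b)_{b\ne a}\mid X^a,\Xi\big).
\]
Under $P_0$ the $X^a$ are independent given $Y^-$, which is a function of $\Xi$. So the first
part is at most $I_0(X_1;\Xi\mid Y^-)\le t\cdot I(X_1;\Xi\mid Y^-)$. For the $a$th term of the
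second part, exchange $C_b$ with the spare cluster $C_{K+j,b}$, for all $b\ne a$. This symmetry
of $P_0$ fixes $\Delta^a$, only permutes the entries of $\Xi$, and turns $(\Delta^b)_{b\ne a}$
into a part of $F_j$. So the term is at most $I_0(\bar\pi^a;F_j\mid X^a,\Xi)$. Now (iii) follows
from \eqref{eq:j} and \eqref{eq:ds}.
\end{proof}

From now on $j$, $\Xi$, $W=W^j$ and $R=R^j$ are fixed.

\subsection{The Traces of a Link Cancel}

For $i\in R\cup\{1\}$, let $h_i$ consist of the state of row $i$ and the setting of the free
pairs of its clusters. Let $\cV$ consist of $\rho$ and of all the random choices that define the
segment, except these $h_i$. Given $\cV$, the $h_i$ are independent and uniform under $P$, and
they affect only the inputs of their own rows and of $W$.

Let $\cG_i$ be the set of values of $h_i$ that make every vertex of row $i$ consistent with its
local history. For a possible value $y$ of $Y$, let $A(y)$ be the number of tuples
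$(h_i)_{i\in R}\in\prod_{i\in R}\cG_i$ which, together with $Y=y$, make every vertex of $W$
consistent with its local history. If $h$ is a value of $h_1$, or a setting of the free pairs of
row $1$, then $A(h)$ denotes the value of $A$ at its ports. By the rectangle property,
\begin{equation}
\label{eq:post}
 \text{given }(\cV,\Pi),\text{ the probability that }h_1=h\text{ is proportional to }A(h),
 \text{ for }h\in\cG_1 .
\end{equation}

The function $A$ is determined by $(\cV,\Pi)$. It is also determined by $(\Lambda,F_j)$. Using
fresh randomness, draw $\iota$ uniformly from $\{1,\ldots,A(Y)\}$, and let $\zeta=(A,\iota)$.
Define
\[ \Phi(y)=\text{the distribution of $\zeta$ under $P$, given $\Xi$ and $Y=y$}. \]
If $y$ has probability zero given $\Xi$, let $\Phi(y)$ be concentrated on a new symbol. The map
$\Phi$ depends only on $\Xi$. It describes what the block can sense about the ports of row $1$.
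By Lemma~\ref{lm:pin}(ii), both under $P$ and under $P_0$,
\begin{equation}
\label{eq:channel}
 (\Xi,\Delta,\zeta)\approx(\Xi,\Delta,\zeta'),\qquad
 \text{where $\zeta'$ is a fresh draw from $\Phi(Y)$}.
\end{equation}

Let $Z$ be $(\Xi,\Delta)$ with $h_1$ removed. It is determined by $(\cV,\Pi)$, and it determines
$\cG_1$, $\cH^0$ and all the sets $\cH^{a,b}$.

\begin{lemma}
\label{lm:decouple}
Under $P$, we have $(Z,h_1,\zeta)\approx(Z,h',\zeta)$, where $h'$ is a fresh uniform element of
$\cG_1$.
\end{lemma}

\begin{proof}
Given $(\cV,\Pi)$, the tuple $(h_i)_{i\in R\cup\{1\}}$ is uniform on a subset of
$\prod_i\cG_i$. Let $\phi$ be the relative size of this subset, and let
$s=\sum_{w\in W}|\pi_w|$.

Fix $\cV$, and run the protocol with the replies of $W$ replaced by fair coins. A history that
had probability $p>0$ now has probability $p\cdot2^{-s}/\phi$. These probabilities sum to at
most $1$, so $\E[2^{-s}/\phi]\le1$. By Jensen's inequality and \eqref{eq:budget},
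$\E\ln(1/\phi)\le\E s\le5t^2kr$.

Now $\ln(1/\phi)$ is the divergence of the tuple from the uniform distribution on
$\prod_i\cG_i$. By (F2) and the symmetry among the $L+1$ rows, the expected divergence of $h_1$
from the uniform distribution on $\cG_1$ is at most $5t^2kr/L=5t^2\epsilon^2$. Let $\bar A$ be
the average of $A$ over $\cG_1$, and let $\eta$ be the average of $|A(h)/\bar A-1|$ over
$h\in\cG_1$. By \eqref{eq:post} and (F1), $\E\eta$ is small.

Given $(\cV,\Pi)$, the pair $(h_1,\iota)$ takes a value $(h,i)$ with probability
$\mathbf 1[i\le A(h)]/(|\cG_1|\bar A)$. For $(h',\iota)$, the indicator is replaced by its
average over $\cG_1$. So the $\ell_1$ distance between the two distributions is at most the
average of $|A(h)-A(h'')|/\bar A$ over $h,h''\in\cG_1$, which is at most $2\eta$.
\end{proof}

\begin{lemma}
\label{lm:link}
Let $1\le a<t$. Under $P_0$,
\begin{enumerate}
\item[(i)] $Y^{a,a+1}$ is close to being uniform and independent of
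$(\Xi,\Id(u_1),\ldots,\Id(u_t))$;
\item[(ii)] the expectation of $\TV(\Phi(Y),\Phi(Y^{a,a+1}))$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that resampling imitates a real link:
\begin{equation}
\label{eq:imitate}
 (Z,Y^{a,a+1})\text{ under }P_0\ \approx\ (Z,Y)\text{ under }P_a.
\end{equation}
For $\sigma\in\{0,a\}$, restrict the distribution of $(Z,h')$ to the event that $h'$ has state
$\sigma$, multiply it by $t$, and drop the state. Call the resulting measure $\nu_\sigma$. By
Lemma~\ref{lm:decouple}, it is within small $\ell_1$ distance of the distribution of $Z$ and the
free pairs of row $1$ under $P_\sigma$.

For each value of $Z$, the measures $\nu_0$ and $\nu_a$ are uniform on $\cH^0$ and on
$\cH^{a,a+1}$, with the same weight per point. Let $\nu'$ be the image of $\nu_0$ under
resampling. Then the pointwise minimum of $\nu'$ and $\nu_a$ has mass at least
$\int\min\{1,\theta^{a,a+1}\}\,d\nu_0$. By Lemma~\ref{lm:absorb}, this is at least $1$ minus a
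small quantity. The masses of $\nu'$ and $\nu_a$ exceed $1$ by at most a small quantity. So
their $\ell_1$ distance is small, and \eqref{eq:imitate} follows.

Part (i) follows from \eqref{eq:imitate} and Lemma~\ref{lm:pin}(i).

For (ii), let $\Psi$ be the distribution of $\zeta$ given $Z$, under $P$. The variables $h'$ and
$\zeta$ are independent given $Z$, and $(Z,h')\approx(Z,h_1)$. So by Lemma~\ref{lm:decouple},
$(Z,h_1,\zeta)$ is close to $(Z,h_1)$ followed by a fresh draw from $\Psi$. By
\eqref{eq:channel}, it is also close to $(Z,h_1)$ followed by a fresh draw from $\Phi(Y)$. Hence
$\TV(\Phi(Y),\Psi)$ has small expectation under $P$, and therefore under $P_0$ and under $P_a$.
By \eqref{eq:imitate}, $\E_0\TV(\Phi(Y^{a,a+1}),\Psi)$ is small too. The triangle inequality
gives (ii).
\end{proof}

\subsection{From Links to the Shortcut}

\begin{lemma}
\label{lm:chain}
The quantity $\E_0\TV(\Phi(Y),\Phi(Y^{1,t}))$ is small.
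\end{lemma}

\begin{proof}
Note that $\cH_a(x)$ is determined by $\Xi$, $\Delta^a$ and $x$. Consider the following
auxiliary experiment. Draw $\Xi$ as under $P_0$, and draw two independent uniform identities
$x_1,x_2$. Set $x_a=x_1$ for odd $a$, and $x_a=x_2$ for even $a$. Then do the following
independently for each layer $a$.
\begin{itemize}
\item Draw $\Delta^a$ from its distribution under $P_0$ given $\Xi$ and $\Id(u_a)=x_a$. (If this
condition has probability zero, condition on $\Xi$ only.) Let $V_a^0$ be its port matrix.
\item Let $V_a^1$ be the port matrix of a uniform element of $\cH_a(x_{a+1})$. If this set is
empty, let $V_a^1=V_a^0$.
\item Let $V_a^*$ be a fresh uniform $0/1$ matrix of the same size.
\end{itemize}
For $\sigma\in\{0,1,*\}^t$, write $V^\sigma=(V_1^{\sigma_1},\ldots,V_t^{\sigma_t})$. Call
$(\sigma,\sigma')$ an {\em $(a,b)$-move} if $\sigma_a=\sigma_b=0$, $\sigma'_a=\sigma'_b=1$, and
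the two vectors agree elsewhere. We claim that for $a,b$ of different parity, every $(a,b)$-move
satisfies
\begin{equation}
\label{eq:move}
 (\Xi,x_a,x_b,V^\sigma,V^{\sigma'})\ \approx\
 (\Xi,\Id(u_a),\Id(u_b),Y,Y^{a,b})\text{ under }P_0 .
\end{equation}

Suppose first that $\sigma_c=*$ for all $c\ne a,b$. Start from the right side. By
Lemma~\ref{lm:pin}(iii), we may draw the $\Delta^c$ independently given $\Xi$. By
Lemma~\ref{lm:pin}(i), we may then replace the distributions of $\Id(u_a)$, of $\Id(u_b)$, and of
$Y_c$ for $c\ne a,b$, all given $\Xi$, by uniform ones. Each step has a small cost in total
variation distance. Since $x_{a+1}=x_b$ and $x_{b+1}=x_a$, the result is exactly the left side.

Apply this case to a layer $c$ and a layer adjacent to it. Together with Lemmas~\ref{lm:pin}(i)
and~\ref{lm:link}(i), it shows that
\[ (\Xi,x_1,x_2,V_c^0)\approx(\Xi,x_1,x_2,V_c^*)\approx(\Xi,x_1,x_2,V_c^1). \]
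The layers are independent given $(\Xi,x_1,x_2)$. So we may replace the entries $*$ by $0$ or
$1$, one at a time, at a small cost for each. This proves \eqref{eq:move} for all moves.

By \eqref{eq:move} and Lemma~\ref{lm:link}(ii), the distance
$\TV(\Phi(V^\sigma),\Phi(V^{\sigma'}))$ has small expectation for every $(a,a+1)$-move. Recall
that $t$ is even. The moves $(1,2),(3,4),\ldots,(t-1,t)$ lead from $00\cdots00$ to
$11\cdots11$. The moves $(2,3),(4,5),\ldots,(t-2,t-1)$ lead from $10\cdots01$ to $11\cdots11$. By
the triangle inequality,
\[ \TV\big(\Phi(V^{00\cdots00}),\Phi(V^{10\cdots01})\big) \]
has small expectation. These two vectors form a $(1,t)$-move, so \eqref{eq:move} completes the
proof.
\end{proof}

It remains to turn this into a statement about histories. Unless $\Phi(y)$ is concentrated on the
new symbol, it is supported on pairs $(A,\iota)$ with $\iota\le A(y)$. So a fresh draw from
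$\Phi(Y)$ satisfies $\iota\le A(Y^{1,t})$ with probability at least
$1-\TV(\Phi(Y),\Phi(Y^{1,t}))$. Resampling uses only $(\Xi,\Delta)$ and fresh randomness. Hence,
by \eqref{eq:channel} and Lemma~\ref{lm:chain},
\begin{equation}
\label{eq:index}
 P_0\big[\iota>A(Y^{1,t})\big]\ \text{ is small.}
\end{equation}

Fix a value $o$ of $(\cV,\Pi)$ with $P_0(o)>0$. It determines $A$, $\cH^0$, $\cH^{1,t}$ and
$\theta=\theta^{1,t}$. The random choices have the same distribution under $P_0$ and under $Q$,
and the shortcut changes only the inputs of $u_1$ and $u_t$. By the rectangle property,
\[ \frac{Q(o)}{P_0(o)}=\frac{\sum_{h\in\cH^{1,t}}A(h)}{\sum_{h\in\cH^0}A(h)} . \]
Let $p(o)=P_0[\iota\le A(Y^{1,t})\mid o]$, and suppose that $\theta>0$. Under $P_0$ and given $o$,
the setting of the free pairs of row $1$ and the index $\iota$ are uniform on
$\{(h,i):h\in\cH^0,\ 1\le i\le A(h)\}$. Write $h^+$ for the result of $(1,t)$-resampling applied to
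$h$. Since resampling maps the uniform distribution on $\cH^0$ to that on $\cH^{1,t}$,
\[
 p(o)=\frac{\sum_{h\in\cH^0}\E_{h^+}\min\{A(h),A(h^+)\}}{\sum_{h\in\cH^0}A(h)}
 \le\frac{\sum_{h\in\cH^0}\E_{h^+}A(h^+)}{\sum_{h\in\cH^0}A(h)}
 =\frac1\theta\cdot\frac{Q(o)}{P_0(o)} .
\]
Thus $Q(o)/P_0(o)\ge\theta\cdot p(o)$, which is also true when $\theta=0$. The total variation
distance between the distributions of $(\cV,\Pi)$ under $P_0$ and $Q$ is therefore
\[
 \E_0\max\Big\{0,\,1-\frac{Q(o)}{P_0(o)}\Big\}
 \le\E_0\max\{0,1-\theta\}+\E_0[1-p(o)] .
\]
The two terms are small, by Lemma~\ref{lm:absorb} and by \eqref{eq:index}. The bound
\eqref{eq:hide} is trivial for $k>\kappa$, so we have proved the following theorem.

\begin{theorem}
\label{thm:hide}
There is an absolute constant $c_0$ such that for every even $t\ge4$, every integer $\kappa\ge2$,
and every coordinator protocol of cost $k$ on a segment with $N=5t\kappa^{15}$ vertices, the
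distributions of the history with and without the shortcut are at total variation distance at most
$t^{c_0}\sqrt{k/\kappa}$.
\end{theorem}

\end{document}
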